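# Γ-convergence of the Aviles–Giga functional in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Γ-limit of the Aviles–Giga functional on a bounded $C^2$ domain of $\mathbb R^n$, $n\ge3$. It vanishes at every function with $|\nabla u|\le1$, and the energy of the recovery family decays like a power of $\varepsilon$. The result also holds under the usual boundary conditions. Thus folds carry no energy in the limit, and the compactness theorem known in the plane fails in every higher dimension.

## 1. Introduction and statement of the main results

Let $\Omega\subset\mathbb R^n$ be a bounded, connected open set of class $C^2$. Let $\nu$ be its outer normal and $d$ the signed distance to $\partial\Omega$, positive in $\Omega$. For $\varepsilon>0$ and $u\in H^2(\Omega)$, the functional of Aviles and Giga [2] is
$$
E_\varepsilon(u):=\int_\Omega \varepsilon|\nabla^2u|^2+\frac1\varepsilon\big(1-|\nabla u|^2\big)^2\,dx .
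$$
We put $E_\varepsilon(u)=+\infty$ if $u\notin H^2(\Omega)$, and we set
$$
\mathcal L:=\{u\in W^{1,\infty}(\Omega);\ |\nabla u|\le1\text{ a.e.}\},\qquad
\mathcal S:=\{u\in\mathcal L;\ |\nabla u|=1\text{ a.e.}\},
$$
$$
\mathcal A:=\{u\in H^2(\Omega);\ u=0\text{ and }\partial_\nu u=-1\text{ on }\partial\Omega\}.
$$
The purpose of this paper is to prove

**Theorem 1.1.** *Let $n\ge3$ and $1\le p<\infty$. As $\varepsilon\to0$,*

*i) $E_\varepsilon$ Γ-converges in $L^p(\Omega)$ to the functional equal to $0$ on $\mathcal L$ and to $+\infty$ elsewhere;*

*ii) $E_\varepsilon$ Γ-converges in $W^{1,p}(\Omega)$ to the functional equal to $0$ on $\mathcal S$ and to $+\infty$ elsewhere.*

*If $E_\varepsilon$ is set equal to $+\infty$ outside $\mathcal A$, both assertions hold with the condition $u=0$ on $\partial\Omega$ added to $\mathcal L$ and $\mathcal S$.*

The upper bound is obtained in a quantitative form, uniformly in $u$.

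**Theorem 1.2.** *There is an absolute constant $\sigma>0$ with the following property. Let $n\ge3$ and $\alpha:=\sigma/(9n+9)$. For every $u\in\mathcal L$ and $0<\varepsilon<\varepsilon_0$, there exists $u_\varepsilon\in C^2(\overline\Omega)$ such that*
$$
\|\nabla u_\varepsilon\|_{L^\infty}\le C,\qquad \|u_\varepsilon-u\|_{L^\infty}+E_\varepsilon(u_\varepsilon)\le C\varepsilon^\alpha. \tag{1.1}
$$
*If $u=0$ on $\partial\Omega$, one can take $u_\varepsilon=d$ near $\partial\Omega$. Moreover,*
$$
\inf_{\mathcal A}E_\varepsilon\le C\varepsilon^\sigma. \tag{1.2}
$$
*The positive constants $C$ and $\varepsilon_0$ depend only on $\Omega$.*

We make three observations about these statements.

• *On compactness.* Take $u=0$ in Theorem 1.2. Then $u_\varepsilon\in\mathcal A$, $E_\varepsilon(u_\varepsilon)\to0$, $\nabla u_\varepsilon\rightharpoonup0$, and $|\nabla u_\varepsilon|\to1$ in $L^2$. Hence no subsequence of $(\nabla u_\varepsilon)$ converges in $L^1$. When $n=2$, bounded energy does imply strong compactness of the gradients [1, 8].

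• *On the rate.* For $u\in\mathcal A$ one has $\int_\Omega\Delta u=-\mathcal H^{n-1}(\partial\Omega)$, so $\inf_{\mathcal A}E_\varepsilon\ge c\,\varepsilon$. The minimal energy therefore lies between two positive powers of $\varepsilon$. Our exponents are not optimized, and we leave the best ones open.

• *On the integrand.* Theorem 1.2 remains true if $|\nabla^2u|^2$ is replaced by $(\Delta u)^2$, because $(\Delta u)^2\le n|\nabla^2u|^2$.

The same phenomenon occurs for exact solutions of the eikonal equation. Given a Borel function $f:(0,2]\to[0,+\infty)$ and $u\in\mathcal S$ with $\nabla u\in BV(\Omega)$, define
$$
F_f(u):=\int_{J_{\nabla u}}f\big(|\nabla u^+-\nabla u^-|\big)\,d\mathcal H^{n-1},
$$
where $J_{\nabla u}$ is the jump set of $\nabla u$.

**Proposition 1.3.** *Let $n\ge3$ and $1\le p<\infty$. If $f\not\equiv0$, then $F_f$ is not lower semicontinuous for the strong convergence in $W^{1,p}(\Omega)$.*

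Aviles and Giga [2] conjectured that the limit of $E_\varepsilon$ is $F_f$ with $f(t)=t^3/3$, which is the cost of a one-dimensional transition layer. In the plane, the lower bound was established by Jin and Kohn [10], Aviles and Giga [3], and Ambrosio, De Lellis and Mantegazza [1]. The matching upper bound for $\nabla u\in BV$ is due to Conti and De Lellis [6] and to Poliakovsky [12].

For $n\ge3$, the closest earlier result is that of De Lellis [7]. He showed that the fold $|x_3|$ can be approximated with strictly less energy than the one-dimensional layer, so that the conjectured formula is not the Γ-limit. Poliakovsky [13] later gave upper and lower bounds, for a general class of problems, in terms of two abstract cell formulas. To the best of our knowledge, neither the Γ-limit nor the question of compactness had been settled for $n\ge3$.

Parts of our proof resemble the scheme that Brezis and Nguyen [5] used for non-local, non-convex functionals on an interval. They reduce the Γ-limit to the cost $\kappa$ of a single cell. A good profile is modified so that it equals its target near the ends of the cell, the places where it is cut are selected by averaging, and rescaled copies are put side by side. When $\kappa=0$, a density argument makes the whole limit vanish. Here the target is a planar fold, and we show that its cost is zero.

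The geometric input comes from the physics of smectic liquid crystals. Focal conic domains are solutions of the eikonal equation that are singular only on an ellipse and a hyperbola; their level sets are Dupin cyclides (see Friedel [9]). The iterated filling of a plane by such domains is studied by Bidaux et al. [4], and their use to replace a planar tilt wall by Kleman and Lavrentovich [11]. The configuration in Lemma 2.2 is the one described in these works. What we add are the energy estimates, the truncation, and the passage to curved folds and to arbitrary Lipschitz limits.

## 2. Proof of the main results

Let $E_0$ be one of the limits in Theorem 1.1. In the corresponding topology, we have to check two properties.

(G1) If $u_\varepsilon\to u$, then $\liminf_{\varepsilon\to0}E_\varepsilon(u_\varepsilon)\ge E_0(u)$.

(G2) Every $u$ is the limit of a family $(u_\varepsilon)$ with $\limsup_{\varepsilon\to0}E_\varepsilon(u_\varepsilon)\le E_0(u)$.

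Theorem 1.2 and Property (G2) are proved in Section 2.1, Property (G1) in Section 2.2, and Proposition 1.3 in Section 2.3.

We work with Lipschitz functions and regularize only at the end. For a Lipschitz function $z$ on $\mathbb R^k$ and a measurable set $A\subset\mathbb R^k$, put
$$
D_\varepsilon z(x):=\min_{|\xi|=1}\ \max_{|y|\le\varepsilon}\frac{|z(x+y)-z(x)-\xi\cdot y|}{\varepsilon},\qquad
G_\varepsilon(z,A):=\frac1\varepsilon\int_A(D_\varepsilon z)^2\,dx .
$$
Note that $D_\varepsilon z\le1+\operatorname{Lip}z$. Let $\phi_\varepsilon$ be a standard even mollifier supported in $B(0,\varepsilon)$. If $\xi$ attains the minimum at $x$, then
$$
|\nabla(z*\phi_\varepsilon)(x)-\xi|+\varepsilon|\nabla^2(z*\phi_\varepsilon)(x)|\le C\,D_\varepsilon z(x).
$$
Consequently, for $k=n$,
$$
E_\varepsilon(z*\phi_\varepsilon)\le C(1+\operatorname{Lip}z)^2\,G_\varepsilon(z,\Omega). \tag{2.1}
$$

For $0<b\le1$ and $a:=\sqrt{1-b^2}$, the model fold is
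$$
U(x):=ax_1-b|x_3|,\qquad x\in\mathbb R^3 .
$$
Its gradient has length one and jumps by $2b$ across the plane $\Pi:=\{x_3=0\}$.

### 2.1. Proof of Property (G2)

Four lemmas are needed. In the first three, $C$ denotes an absolute constant. The first concerns packings of discs.

**Lemma 2.1.** *There is an absolute constant $\beta\in(0,1]$ such that, for every $\tau\in(0,1]$, the unit square contains a family of at most $C\tau^{-2}$ disjoint open discs that leaves uncovered an area at most $C\tau^\beta$.*

*Proof.* At step $k=0,1,2,\dots$, inscribe a disc in every open dyadic square of side $2^{-k}$ that meets none of the earlier discs. Let $s_k$ be the area added at step $k$, let $A_k$ be the area still uncovered after that step, and set
$$
P_k:=\sum_{j\le k}2^{j-k}s_j .
$$
Every point uncovered after step $k$ lies within distance $\sqrt2\,2^{-k}$ of a disc of some generation $j\le k$. The annulus of that width around such a disc has area at most $C2^{j-k}$ times the area of the disc. Hence $A_k\le C_0P_k$ for an absolute constant $C_0$.

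Set $Q_k:=2A_k+P_k$. Since $A_{k-1}=A_k+s_k$ and $P_{k-1}=2(P_k-s_k)$, we get
$$
Q_{k-1}-Q_k=P_k\ge\frac{Q_k}{2C_0+1}.
$$
Thus $A_k\le C2^{-\beta k}$ for some $\beta\in(0,1]$. We stop at the first $k$ with $2^{-k}\le\tau$. The number of discs is then at most $\sum_{j\le k}4^j\le C\tau^{-2}$. ∎

Next we remove the fold of $U$ inside a family of ellipses. Consider a locally finite family of disjoint sets
$$
O=c+\{(y_1,y_2,0);\ y_1^2+y_2^2/b^2<r^2\},\qquad c\in\Pi,\quad 0<r\le1,
$$
where $c$ and $r$ vary with $O$. To each $O$ we attach its boundary $\partial O$ in $\Pi$ and the curve
$$
m(t):=c+(-ar\cosh t,\ 0,\ br\sinh t),\qquad t\in\mathbb R .
$$
Let $\Sigma$ be the union of all these ellipses and curves, and let $S:=\Pi\setminus\bigcup O$. Define
$$
V(x):=\sup_{y\in S}\big(ay_1-|x-y|\big),\qquad x\in\mathbb R^3. \tag{2.2}
$$

**Lemma 2.2.** *The function $V$ is $1$-Lipschitz and*
$$
0\le U(x)-V(x)\le\frac{C}{1+|x_3|}. \tag{2.3}
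$$
*For every $x\notin S\cup\Sigma$, there is a unit vector $\xi(x)$ such that*
$$
|V(x+y)-V(x)-\xi(x)\cdot y|\le\frac{|y|^2}{2\operatorname{dist}(x,S\cup\Sigma)}\quad\text{for all }y\in\mathbb R^3, \tag{2.4}
$$
$$
|\xi(x)-\nabla U(x)|\le\frac4{|x_3|}\quad\text{if }x_3\ne0. \tag{2.5}
$$

*Proof.* The function $\psi_x(y):=ay_1-|x-y|$ is concave on $\Pi$. By the Cauchy–Schwarz inequality, $\psi_x\le U(x)$, with equality at the point
$$
\pi(x):=(x_1+a|x_3|/b,\ x_2,\ 0).
$$
Hence $V$ is finite and $1$-Lipschitz, $V\le U$, and
$$
V(x)=U(x)\quad\text{if }\pi(x)\in S. \tag{2.6}
$$
In particular, $V(y)=ay_1$ for $y\in S$. We claim that every $x\notin S$ lies on a segment or half-line along which $V$ has slope one, and whose endpoints belong to $S\cup\Sigma$.

*Case 1: $\pi(x)\in S$.* The map $\pi$ is constant on the half-line that starts at $\pi(x)$ and passes through $x$. On this half-line $V=U$, and its direction is $-\nabla U(x)$. We take
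$$
\xi(x):=\nabla U(x)=\frac{\pi(x)-x}{|\pi(x)-x|}.
$$
Then (2.3) and (2.5) are trivial.

*Case 2: $\pi(x)\in O$ for some $O$.* After a translation, we may assume that $c=0$. For $y\in S$, the segment $[\pi(x),y]$ meets $\partial O$, and by concavity $\psi_x\ge\psi_x(y)$ on this segment. Since $\partial O\subset S$, it follows that
$$
V(x)=\max_{\partial O}\psi_x\quad\text{whenever }\pi(x)\in O. \tag{2.7}
$$
For $y=(r\cos\theta,br\sin\theta,0)\in\partial O$, we compute
$$
|m(t)-y|^2=r^2\big[(a\cosh t+\cos\theta)^2+b^2\sin^2\theta+b^2\sinh^2t\big]=r^2(\cosh t+a\cos\theta)^2 .
$$
Thus $|m(t)-y|=r\cosh t+ay_1$, and $\psi_{m(t)}$ is constant on $\partial O$. Since $\pi(m(t))=(-are^{-|t|},0,0)\in O$, formula (2.7) gives $V(m(t))=-r\cosh t$. Therefore
$$
V(y)-V(m(t))=|y-m(t)|\qquad\text{for all }y\in\partial O,\ t\in\mathbb R .
$$
As $V$ is $1$-Lipschitz, it has slope one along each segment $[m(t),y]$.

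We check that $x$ lies on one of these segments. If $x_3=0$, this is clear with $t=0$. By symmetry, it remains to consider $x_3>0$. Let $\|\cdot\|$ be the norm on $\Pi$ whose open unit ball is $O$. Define $t_0>0$ by $br\sinh t_0=x_3$, and set $s(t):=x_3/(br\sinh t)\in(0,1]$ for $t\ge t_0$. The continuous function
$$
t\mapsto\|\pi(x)-s(t)\pi(m(t))\|-(1-s(t))
$$
is nonnegative at $t_0$ and tends to $\|\pi(x)\|-1<0$ as $t\to+\infty$. At a zero of this function, we have $\pi(x)=s\,\pi(m(t))+(1-s)y$ for some $y\in\partial O$. The map $x\mapsto(\pi(x),x_3)$ is linear and injective on $\{x_3\ge0\}$, so $x=s\,m(t)+(1-s)y$. This proves the claim.

In Case 2 we take $\xi(x):=(y-x)/|y-x|$. Since $|y-\pi(x)|\le2$ and $|\pi(x)-x|\ge|x_3|$, we obtain (2.5). The function $\psi_x$ is $2$-Lipschitz. When $x_3\neq0$, it has a critical point at $\pi(x)$, and its Hessian has operator norm at most $1/|x_3|$. Hence
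$$
U(x)-V(x)\le\psi_x(\pi(x))-\psi_x(y)\le\min\{4,\ 2/|x_3|\},
$$
which gives (2.3).

Finally, let $\varrho:=\operatorname{dist}(x,S\cup\Sigma)>0$ and $\xi=\xi(x)$. By the claim, $V(x\pm\varrho\xi)=V(x)\pm\varrho$. For every $y\in\mathbb R^3$, the Lipschitz bound yields
$$
\varrho-|\varrho\xi-y|\le V(x+y)-V(x)\le|\varrho\xi+y|-\varrho .
$$
Since $|\varrho\xi\pm y|\le\varrho\pm\xi\cdot y+|y|^2/(2\varrho)$, inequality (2.4) follows. ∎

These two lemmas provide a periodic profile of small energy that coincides with $U$ outside a slab. It plays the role of the modified profile in [5, Section 2.1].

**Lemma 2.3.** *Let $\gamma:=\beta/8$, $0<b\le1$, $0<\delta\le1/4$, and $L:=\delta^{-1/2}$. There is a Lipschitz function $v$ on $\mathbb R^3$, of period $1$ in $x_1$ and of period $b$ in $x_2$, such that*
$$
|v|+|\nabla v|\le C,\qquad v=0\ \text{ for }|x_3|\ge2L,
$$
*and, with $T:=(0,1)\times(0,b)\times\mathbb R$,*
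$$
G_\delta(U+v,T)\le Cb^{-1}\delta^\gamma. \tag{2.8}
$$

*Proof.* Take the discs of Lemma 2.1 with $\tau:=\delta^{1/8}$. Apply the map $(y_1,y_2)\mapsto(y_1,by_2,0)$ and repeat the resulting ellipses periodically. Let $S$, $\Sigma$ and $V$ correspond to this family. Then $V-U$ is periodic and $\mathcal H^2(S\cap T)\le Cb\tau^\beta$.

Let $\zeta(x):=\min\{1,(2-|x_3|/L)_+\}$ and define
$$
v:=\zeta\,(V-U),\qquad W:=U+v .
$$
In view of (2.3), only (2.8) requires a proof. Set $\mu(x):=\min\{1,\delta/\operatorname{dist}(x,S\cup\Sigma)\}$. We first show that
$$
D_\delta W\le2\mu+CL^{-2}\quad\text{a.e.} \tag{2.9}
$$
By (2.4) and the Lipschitz bound,
$$
|V(x+y)-V(x)-\xi(x)\cdot y|\le2\delta\mu(x)\quad\text{for }|y|\le\delta .
$$
This gives (2.9) when $|x_3|\le L-\delta$. When $|x_3|>L-\delta$, the function $U$ is affine on $B(x,\delta)$. Put
$$
\xi':=(1-\zeta(x))\nabla U(x)+\zeta(x)\xi(x).
$$
For $|y|\le\delta$, we have
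$$
|W(x+y)-W(x)-\xi'\cdot y|\le2\delta\mu(x)+|\zeta(x+y)-\zeta(x)|\,|(V-U)(x+y)| ,
$$
and the last term is at most $C\delta L^{-2}$ by (2.3). Moreover, by (2.5),
$$
0\le1-|\xi'|^2=\zeta(x)(1-\zeta(x))\,|\xi(x)-\nabla U(x)|^2\le CL^{-2}.
$$
Hence $\xi'$ is within $CL^{-2}$ of a unit vector, and (2.9) is proved.

Clearly $D_\delta W=0$ for $|x_3|>3L$. It remains to integrate $\mu^2$ over $T':=T\cap\{|x_3|\le3L\}$. If $(x_1,x_2,0)\notin S$, the points of $S$ nearest to $x$ belong to $\Sigma$. Thus
$$
\mu(x)^2\le\mathbf 1_S(x_1,x_2,0)\min\Big\{1,\frac{\delta^2}{x_3^2}\Big\}+\min\Big\{1,\frac{\delta^2}{\operatorname{dist}(x,\Sigma)^2}\Big\}. \tag{2.10}
$$
The integral of the first term is at most $C\delta b\tau^\beta$.

Modulo the periods, $\Sigma\cap\{|x_3|\le4L\}$ consists of at most $C\tau^{-2}$ curves, each of length at most $CL/b$. Therefore
$$
|\{x\in T';\ \operatorname{dist}(x,\Sigma)<s\}|\le C\tau^{-2}Lb^{-1}s^2\qquad\text{for }0<s\le1 .
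$$
Summing over dyadic values of $s$ between $\delta$ and $1$, and using $|T'|=6bL$, we bound the integral of the second term in (2.10) by $C\tau^{-2}Lb^{-1}\delta^2|\ln\delta|$. Altogether,
$$
G_\delta(W,T)\le\frac Cb\Big(\tau^\beta+\tau^{-2}L\delta|\ln\delta|+\frac1{\delta L^3}\Big)
=\frac Cb\Big(\delta^{\beta/8}+\delta^{1/4}|\ln\delta|+\delta^{1/2}\Big),
$$
which implies (2.8). ∎

We now insert rescaled copies of this profile along the folds of a minimum of smooth solutions. The positions of the folds are selected by averaging, so that no information on their geometry is needed. From here on,
$$
\sigma:=\gamma/20 .
$$

**Lemma 2.4.** *Let $n\ge3$, $\Lambda\ge1$, $0<h<1$, and let $X\subset\mathbb R^n$ consist of $N\ge1$ points. Let $g_0,\dots,g_N$ be $\Lambda$-Lipschitz functions on $\mathbb R^n$, and set $g:=\min_ig_i$. Assume that, whenever $x\in\Omega$ and $g_i(x)\le g(x)+2h$, the function $g_i$ is of class $C^2$ in $B(x,h)\setminus X$ and satisfies there*
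$$
|\nabla g_i|=1,\qquad|\nabla^2g_i|\le\Lambda\Big(1+\frac1{\operatorname{dist}(\cdot,X)}\Big). \tag{2.11}
$$
*Then, for $0<\varepsilon\le ch^2$, there is a $C$-Lipschitz function $z$ on $\mathbb R^n$ such that $|z-g|\le2h$,*
$$
z=g_0\quad\text{on }\Big\{x\in\Omega;\ g_0(x)\le\min_{i\ge1}g_i(x)-h\Big\}, \tag{2.12}
$$
*and*
$$
G_\varepsilon(z,\Omega)\le CN^3h^{-2}\varepsilon^\sigma. \tag{2.13}
$$
*The positive constants $c$ and $C$ depend only on $\Omega$ and $\Lambda$.*

*Proof.* We use the parameters
$$
\delta:=\varepsilon^{1/10},\quad L:=\delta^{-1/2},\quad R:=\frac{2\varepsilon}\delta,\quad\rho:=\varepsilon^{1/2},\quad\lambda:=8n\Lambda\rho,\quad\eta:=\delta^{\gamma/4}.
$$
Thus $\eta^2=\varepsilon^\sigma$. If $c$ is small, then $\delta$ and $\eta$ are as small as we wish, and
$$
2\Lambda\varepsilon\le R\le RL\le\rho\le\eta^6,\qquad2\lambda\le h. \tag{2.14}
$$

*Step 1: Construction.* Let $t_0:=0$, and let $(t_1,\dots,t_N)\in[0,h]^N$ be a point that will be chosen in Step 3. Set
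$$
\ell_i:=g_i+t_i,\qquad w:=\min_i\ell_i .
$$
Consider the cubes $q$ of a grid of side $\rho$ that meet $\Omega$. There are at most $C\rho^{-n}$ of them. For each one, fix $x_q\in q\cap\Omega$ independently of $(t_i)$, and put
$$
B_q:=B(x_q,2n\rho),\qquad I_q:=\{i;\ \ell_i(x_q)\le w(x_q)+\lambda\}.
$$
On $B_q$, each difference $\ell_i-\ell_j$ stays within $\lambda/2$ of its value at $x_q$. Hence only indices in $I_q$ can attain the minimum $w$ on $B_q$. For $i\in I_q$, we have $g_i(x_q)\le g(x_q)+2h$, so (2.11) holds in $B_q\setminus X$.

Call $q$ *good* if $I_q=\{i,j\}$ has exactly two elements and
$$
\operatorname{dist}(x_q,X)\ge\eta,\qquad b:=\tfrac12|\nabla\ell_i(x_q)-\nabla\ell_j(x_q)|\ge\eta .
$$
Let $q$ be good and let $a:=\sqrt{1-b^2}$. Since $n\ge3$, there is an orthonormal basis $(e_1,\dots,e_n)$ with
$$
\nabla\ell_i(x_q)=ae_1+be_3,\qquad\nabla\ell_j(x_q)=ae_1-be_3 .
$$
Define $\Phi=\Phi_q:B_q\to\mathbb R^3$ by
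$$
\Phi(x):=\Big(e_1\cdot x,\ e_2\cdot x,\ \frac{\ell_i(x)-\ell_j(x)}{2b}\Big).
$$
On $B_q$, we have $w=U\circ\Phi+r_q$, where $r_q(x):=\frac12(\ell_i+\ell_j)(x)-ae_1\cdot x$. By (2.11),
$$
|\nabla\Phi_3-e_3|+|\nabla r_q|\le\omega:=C\rho\eta^{-2}\le\tfrac12\quad\text{on }B_q. \tag{2.15}
$$
In particular, $\Phi$ is $2$-Lipschitz.

Let $v_q$ be the function of Lemma 2.3 for these values of $b$ and $\delta$. Put $\zeta_q(x):=\min\{1,\operatorname{dist}(x,\mathbb R^n\setminus q)/R\}$ and
$$
z:=w+\sum_{q\text{ good}}\zeta_q\,R\,v_q(\Phi_q/R).
$$
Each term of the sum is $C$-Lipschitz, is bounded by $CR$, and vanishes outside its cube. Hence $z$ is $C$-Lipschitz and $|z-g|\le h+CR\le2h$. A cube that meets the set in (2.12) has $I_q=\{0\}$, because $h-\lambda/2>\lambda$. This proves (2.12).

*Step 2: Estimates for fixed $(t_i)$.* For $s>0$, let
$$
Y(s):=\{x\in\Omega;\ |\ell_i(x)-\ell_j(x)|\le s\text{ for some }i\ne j\}.
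$$
Let $Y^*$ be the set of $x\in\Omega$ such that, for some distinct $i,j,k$,
$$
|\ell_i(x)-\ell_j(x)|\le2\Lambda\varepsilon\quad\text{and}\quad|\ell_i(x)-\ell_k(x)|\le2\lambda .
$$
Let $Z$ be the set of points of $\Omega$ within distance $2R$ of a face of the grid, and let $Z'$ be the set of those within distance $2\eta$ of $X$. These two sets do not depend on $(t_i)$, and
$$
|Z|\le CR/\rho,\qquad|Z'|\le CN\eta^n. \tag{2.16}
$$
We split $\Omega$ into four parts. Below, $q$ is the cube that contains $x$.

Let $\Omega_1$ be the set of $x$ such that $z=\ell_i$ on $B(x,\varepsilon)$ for some $i\in I_q$. On $\Omega_1$,
$$
D_\varepsilon z(x)\le C\varepsilon\big(1+1/\operatorname{dist}(x,X)\big).
$$
This follows from (2.11) if $\operatorname{dist}(x,X)\ge2\varepsilon$, and from $D_\varepsilon z\le C$ otherwise. Since $|x|^{-2}$ is locally integrable for $n\ge3$,
$$
G_\varepsilon(z,\Omega_1)\le CN\varepsilon. \tag{2.17}
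$$

Let $\Omega_2:=Z\setminus\Omega_1$. The term added in a good cube vanishes where $|\ell_i-\ell_j|\ge4RL$. By (2.14), it follows that $\Omega\setminus\Omega_1\subset Y(5RL)$. Hence
$$
G_\varepsilon(z,\Omega_2)\le C\varepsilon^{-1}|Y(5RL)\cap Z|. \tag{2.18}
$$

Let $\Omega_3$ be the set of $x\in\Omega\setminus(\Omega_1\cup Z)$ whose cube is not good. For such $x$, we have $z=w$ on $B(x,\varepsilon)$. Since $x\notin\Omega_1$, there are $i\ne j$ in $I_q$ with $|\ell_i(x)-\ell_j(x)|\le2\Lambda\varepsilon$. There are three possibilities.

- If $I_q$ has a third element, then $x\in Y^*$.
- If $\operatorname{dist}(x_q,X)<\eta$, then $x\in Z'$.
- Otherwise $b<\eta$. Then $|\nabla w-\nabla\ell_i(x_q)|\le2\eta+C\rho/\eta$ a.e. in $B_q$, so $D_\varepsilon z(x)\le C\eta$.

Therefore
$$
G_\varepsilon(z,\Omega_3)\le C\varepsilon^{-1}\big(|Y^*|+|Y(2\Lambda\varepsilon)\cap Z'|+\eta^2|Y(2\Lambda\varepsilon)|\big). \tag{2.19}
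$$

Let $\Omega_4$ be the set of $x\in\Omega\setminus(\Omega_1\cup Z)$ whose cube is good. For such $x$, we have $|\Phi_3(x)|\le3RL$, since otherwise $x\in\Omega_1$. Moreover, $\zeta_q=1$ on $B(x,\varepsilon)$. As $U$ is positively homogeneous of degree one,
$$
z=R\,W(\Phi/R)+r_q\quad\text{on }B(x,\varepsilon),\qquad\text{where }W:=U+v_q .
$$
The map $\Phi/R$ sends $B(x,\varepsilon)$ into $B(\Phi(x)/R,\delta)$. If $\xi\in\mathbb R^3$ is a unit vector, so is $\xi_1e_1+\xi_2e_2+\xi_3e_3$. Together with (2.15), this gives
$$
D_\varepsilon z(x)\le2(D_\delta W)(\Phi(x)/R)+C\omega .
$$
By (2.15) again, the map $x\mapsto(\Phi(x),e_4\cdot x,\dots,e_n\cdot x)$ is bi-Lipschitz on $B_q$ with constant $2$. The set $\Phi(q)/R$ meets at most $C\rho^2/(bR^2)$ periodic translates of $T$. We change variables and use $R\delta=2\varepsilon$, (2.8) and (2.14) to get
$$
\begin{aligned}
G_\varepsilon(z,\Omega_4\cap q)&\le\frac C\varepsilon\Big(\rho^{n-3}R^3\,\frac{\rho^2}{bR^2}\,\delta\,G_\delta(W,T)+\omega^2\rho^{n-1}RL\Big)\\
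&\le C\rho^{n-1}\big(\eta^{-2}\delta^\gamma+\eta^{-4}RL\big)\le C\rho^{n-1}\eta^2 .
\end{aligned}
$$
Every good cube has $x_q\in Y(\lambda)$, so
$$
G_\varepsilon(z,\Omega_4)\le C\rho^{n-1}\eta^2\,\#\{q;\ x_q\in Y(\lambda)\}. \tag{2.20}
$$

*Step 3: Choice of $(t_i)$.* Equip $[0,h]^N$ with the uniform probability measure, and fix $x\in\Omega$. Among two distinct indices at least one is nonzero, and among three at least two are nonzero. By Fubini's theorem, the probability that $x\in Y(s)$ is at most $CN^2s/h$, and the probability that $x\in Y^*$ is at most $CN^3\varepsilon\rho/h^2$.

In view of (2.16), the mean of the sum of the right-hand sides of (2.17)–(2.20) is at most
$$
CN^3h^{-2}\Big(\varepsilon+\frac{R^2L}{\rho\,\varepsilon}+\rho+\eta^n+\eta^2\Big).
$$
Since $R^2L/(\rho\varepsilon)=4\varepsilon^{1/4}$, this is at most $CN^3h^{-2}\varepsilon^\sigma$. We choose $(t_i)$ at which the sum does not exceed its mean, and (2.13) follows. ∎

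To apply Lemma 2.4, we approximate an arbitrary element of $\mathcal L$ by a minimum of cones.

*Proof of Theorem 1.2.* There is $M=M(\Omega)\ge1$ such that any $x,y\in\Omega$ can be joined in $\Omega$ by a path of length at most $|x-y|+M|x-y|^2$. For nearby points close to $\partial\Omega$, write $\Omega$ locally as the epigraph of a $C^2$ function and lift the segment $[x,y]$ by $C|x-y|^2$. For distant points, use that the geodesic diameter of $\Omega$ is finite. Thus every $u\in\mathcal L$ satisfies
$$
|u(x)-u(y)|\le|x-y|+M|x-y|^2. \tag{2.21}
$$
When no boundary condition is required, we subtract a constant and assume that $\|u\|_{L^\infty}\le C$. When $u=0$ on $\partial\Omega$, we have $|u|\le d$.

Let $h>0$ be small, depending only on $\Omega$. Set
$$
s:=h^{1/3},\qquad r:=s/(2M),\qquad\tilde u:=(1-s)u .
$$
Choose $X=\{x_1,\dots,x_N\}\subset\Omega$, with $N\le Ch^{-n}$, such that every point of $\Omega$ is within distance $h$ of $X$. For $1\le i\le N$, define
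$$
g_i(x):=\tilde u(x_i)+3h+|x-x_i|+M\operatorname{diam}(\Omega)\,(|x-x_i|-r)_+ .
$$
Put $g_0:=d$ if the boundary condition is required, and $g_0:=g_1$ if not. Let $g:=\min_{i\ge0}g_i$.

For $0\le t\le\operatorname{diam}\Omega$, we have $Mt^2\le st/2+M\operatorname{diam}(\Omega)(t-r)_+$. Hence (2.21) gives, for $x\in\Omega$ and $i\ge1$,
$$
g_i(x)\ge\tilde u(x)+3h+\frac s2|x-x_i|. \tag{2.22}
$$
Using also the point of $X$ nearest to $x$, we find
$$
\tilde u\le g\le\tilde u+6h\quad\text{in }\Omega. \tag{2.23}
$$

We check the hypothesis of Lemma 2.4. Suppose that $x\in\Omega$ and $g_i(x)\le g(x)+2h$. If $i\ge1$, then (2.22) and (2.23) give $|x-x_i|\le10h^{2/3}$. For small $h$, we get $B(x,h)\subset B(x_i,r)$, and on this ball $g_i$ equals $|\cdot-x_i|$ plus a constant. If $i=0$ and $g_0=d$, then $d(x)\le(1-s)d(x)+8h$, that is, $d(x)\le8h^{2/3}$. So $B(x,h)$ lies in a fixed neighborhood of $\partial\Omega$ in which $d$ is $C^2$, $|\nabla d|=1$, and $\nabla^2d$ is bounded. Thus (2.11) holds with $\Lambda=\Lambda(\Omega)$.

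For $\varepsilon\le ch^2$, let $z$ be the function given by Lemma 2.4. Without boundary condition, we set $u_\varepsilon:=z*\phi_\varepsilon$. From (2.1), (2.13) and (2.23), we obtain
$$
\|\nabla u_\varepsilon\|_{L^\infty}\le C,\qquad\|u_\varepsilon-u\|_{L^\infty}\le Ch^{1/3},\qquad E_\varepsilon(u_\varepsilon)\le Ch^{-3n-2}\varepsilon^\sigma. \tag{2.24}
$$

With the boundary condition, (2.22) shows that $g_i\ge2h\ge d+h$ on $\{0<d\le h\}$ for all $i\ge1$. By (2.12), $z=d$ on this set. Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,+\infty)$. We set
$$
u_\varepsilon:=d+\chi(d/h)\,(z*\phi_\varepsilon-d).
$$
On $\{h/4\le d\le h/2\}$, the function $z*\phi_\varepsilon-d=d*\phi_\varepsilon-d$ is $O(\varepsilon^2)$, its gradient is $O(\varepsilon)$, and its Hessian is $O(1)$. Hence
$$
|\nabla u_\varepsilon-\nabla d|\le C\varepsilon\quad\text{and}\quad|\nabla^2u_\varepsilon|\le C\qquad\text{on }\{0<d\le h/2\},
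$$
and this region contributes at most $C\varepsilon$ to the energy. Elsewhere in $\Omega$, $u_\varepsilon=z*\phi_\varepsilon$. So (2.24) holds again, and $u_\varepsilon=d$ near $\partial\Omega$.

The choice $h:=\varepsilon^{\sigma/(3n+3)}$ satisfies $\varepsilon\le ch^2$ for small $\varepsilon$, and it turns (2.24) into (1.1). Taking instead $u=0$ and a fixed small $h$ gives (1.2). ∎

*Proof of Property (G2).* We may assume that $E_0(u)=0$. Let $(u_\varepsilon)$ be given by Theorem 1.2, with $u_\varepsilon\in\mathcal A$ if the boundary conditions are imposed. Then $u_\varepsilon\to u$ uniformly and $E_\varepsilon(u_\varepsilon)\to0$. This settles case i).

In case ii), we have $|\nabla u|=1$ a.e. Since $\nabla u_\varepsilon\rightharpoonup\nabla u$ and $|\nabla u_\varepsilon|\to1$ in $L^2(\Omega)$, the gradients converge strongly in $L^2(\Omega)$. They are uniformly bounded, so they also converge in $L^p(\Omega)$. ∎

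### 2.2. Proof of Property (G1)

Let $u_\varepsilon\to u$, and suppose that $E_{\varepsilon_k}(u_{\varepsilon_k})$ is bounded along a sequence $\varepsilon_k\to0$. It suffices to show that $E_0(u)=0$.

The energy bound gives $|\nabla u_{\varepsilon_k}|\to1$ in $L^2(\Omega)$, so $u_{\varepsilon_k}\rightharpoonup u$ in $H^1(\Omega)$. By convexity,
$$
\int_\Omega(|\nabla u|-1)_+\,dx\le\liminf_{k\to\infty}\int_\Omega(|\nabla u_{\varepsilon_k}|-1)_+\,dx=0 .
$$
Thus $u\in\mathcal L$. If the convergence holds in $W^{1,p}(\Omega)$, then $|\nabla u|=1$ a.e. If $u_{\varepsilon_k}\in\mathcal A$, then $u\in H^1_0(\Omega)$. This proves (G1), and Theorem 1.1 follows. ∎

### 2.3. Proof of Proposition 1.3

Choose $b\in(0,1]$ with $f(2b)>0$, and assume that $0\in\Omega$. Regard $U$ as a function on $\mathbb R^n$, so that $F_f(U)>0$. For $\tau\in(0,1]$, let $V_\tau$ be the function (2.2) associated with the periodic family of ellipses obtained from Lemma 2.1, as in the proof of Lemma 2.3.

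By (2.4), $V_\tau$ is locally $C^{1,1}$ outside $S\cup\Sigma$, and $|\nabla V_\tau|=1$ there. By (2.6), $\nabla^2V_\tau=0$ a.e. on $\pi^{-1}(S)$, and $V_\tau=U$ near every point of $S\setminus\Sigma$. Outside $\pi^{-1}(S)$, both endpoints of the segments found in Lemma 2.2 lie on $\Sigma$. There (2.4) holds with $\operatorname{dist}(x,\Sigma)$ in the denominator. Hence
$$
|\nabla^2V_\tau|\le\frac C{\operatorname{dist}(\cdot,\Sigma)}\quad\text{a.e.}
$$
The set $\Sigma$ is a locally finite union of smooth curves in $\mathbb R^3$. So the right-hand side is locally integrable, and $\Sigma$ is removable for bounded $BV$ functions. It follows that $\nabla V_\tau\in BV_{\rm loc}(\mathbb R^3)$. Its jump set is $S$ up to an $\mathcal H^2$-null set, and the jump has size $2b$.

Set $u_\tau(x):=\tau V_\tau(x_1/\tau,x_2/\tau,x_3/\tau)$. Then $u_\tau\in\mathcal S$, and $u_\tau\to U$ uniformly as $\tau\to0$, by (2.3). All the gradients have length one, so $u_\tau\to U$ in $W^{1,p}(\Omega)$. On the other hand, Lemma 2.1 gives
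$$
F_f(u_\tau)\le Cf(2b)\,\tau^\beta\to0 .
$$
Since $F_f(U)>0$, the functional $F_f$ is not lower semicontinuous at $U$. ∎
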